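# All higher Virasoro–Bott classes vary independently

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Virasoro–Bott cocycle is the fibre integral of the Godbillon–Vey class. In codimension $n$ there are $p(n+1)-1$ such classes, where $p$ is the partition function. They form the first nonzero Gelfand–Fuks cohomology group. We prove that for every $n$ they simultaneously take arbitrary real values on $\pi_{2n+1}$ of Haefliger's classifying space. It follows that Bott's higher cocycles are independent on the diffeomorphism group of every closed oriented manifold. We also solve Billig's problem on the abelian extension of $\mathrm{Diff}(\mathbb T^n)$ by $\Omega^1/d\Omega^0$.

## 1. Introduction

The Virasoro–Bott cocycle has been generalized to dimension $n>1$ in two ways. Bott [Bo] kept real coefficients and obtained a family of $(n+1)$-cocycles. The basic question about them is whether they are independent. Billig [Bi] kept the degree $2$ and took differential forms as coefficients. He left open whether one of the two Lie algebra cocycles used in toroidal representation theory integrates to the group. We answer both questions.

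### The classes

Let $\Lambda=\mathbb R[c_1,c_2,\dots]=\bigoplus\Lambda_q$, where $c_i$ has weight $i$. We evaluate $\Lambda$ on square matrices by $\det(1+tA)=\sum c_i(A)t^i$. Let $I_n\subset\Lambda_{n+1}$ be spanned by all monomials other than $c_{n+1}$. Then
$$\dim I_n=p(n+1)-1=1,\ 2,\ 4,\ 6,\ 10,\ 14,\ 21,\dots$$

Let $F_n=B\overline\Gamma_n$ be Haefliger's classifying space for $C^\infty$ foliations of codimension $n$ with framed normal bundle [Ha]. Let $\theta$ be a Bott connection for such a foliation, with curvature $\Omega$. For $\varphi\in\Lambda_{n+1}$ we have $\varphi(\Omega)=0$, so the Chern–Simons form $T\varphi(\theta)$ is closed. It defines a class
$$s(\varphi)\in H^{2n+1}(F_n;\mathbb R).$$
In the usual notation $s(c_ic_J)=[h_ic_J]$, and $s(c_1^{n+1})$ is the Godbillon–Vey class.

The Gelfand–Fuks cohomology of formal vector fields on $\mathbb R^n$ vanishes in degrees $1,\dots,2n$ and equals $I_n$ in degree $2n+1$. The map $s|_{I_n}$ is the Bott–Haefliger characteristic homomorphism [BH] in that degree.

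### Previous results

- Thurston proved that the Godbillon–Vey class varies continuously, first for $n=1$ [T1] and then for all $n$ (see [Mi]).
- Rasmussen [R] proved that the two classes for $n=2$ vary independently.
- Heitsch [He] proved independent variation for certain subfamilies in higher codimension.
- Hurder [Hu1, Hu3] extended these results and transferred them to homotopy groups and diffeomorphism groups. He obtained $v_n$ independently varying classes, with $v_n\to\infty$.

Fuks [F] announced general nontriviality results in 1977, but to my knowledge no complete proof has appeared. Surveys are [Hu2, Hu3]; the latter reports that the picture has been essentially unchanged since the 1980s.

### New results

**Theorem A.** *For every $n\ge1$, evaluation of the classes $s(\varphi)$ is a surjection*
$$\pi_{2n+1}(F_n)\longrightarrow I_n^*\cong\mathbb R^{\,p(n+1)-1}.$$
*In particular, the Bott–Haefliger homomorphism is injective in degree $2n+1$.*

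To my knowledge this was known only for $n=1,2$. For $n\geq 2$, pull back along a degree one map $\mathbb T^{2n+1}\to S^{2n+1}$ and apply Thurston's existence theorem [T3]. This shows that $\mathbb T^{2n+1}$ has a framed codimension $n$ foliation with any prescribed secondary characteristic numbers.

Let $I_n^{\rm odd}\subset I_n$ be spanned by the monomials containing some $c_i$ with $i$ odd. It equals $I_n$ for even $n$, and has dimension $p(n+1)-p(\frac{n+1}2)$ for odd $n$. The corresponding classes need no framing. For a closed connected oriented $n$-manifold $M$, their fibre integrals are Bott's classes
$$B_\varphi\in H^{n+1}(\mathrm{Diff}^+(M)^\delta;\mathbb R),$$
where $\delta$ denotes the discrete topology. For $M=S^1$ this is the Virasoro–Bott class. Below degree $n+1$ the continuous cohomology of $\mathrm{Diff}(M)$ is purely topological [Na, Corollary 1.3].

**Theorem B.** *For every such $M$, Bott's classes define a surjection*
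$$H_{n+1}(\mathrm{Diff}^+(M)^\delta;\mathbb Z)\to (I_n^{\rm odd})^*,$$
*and they generate a free graded-commutative algebra on $I_n^{\rm odd}$. For $M=\mathbb T^n$, the classes $B_\varphi$ are defined for all $\varphi\in I_n$, and both statements hold with $I_n$ in place of $I_n^{\rm odd}$.*

Now let $\mathcal K=\Omega^1(\mathbb T^n)/d\Omega^0(\mathbb T^n)$, and write $v^J$ for the Jacobian matrix of a vector field. Consider the $\mathcal K$-valued cocycles
$$\tau_1(v,w)=\mathrm{Tr}(v^Jdw^J),\qquad \tau_2(v,w)=\mathrm{Tr}(v^J)\,\mathrm{Tr}(dw^J).$$
Billig integrated $\tau_2$ and $d\tau_1$, and posed the integration of $\tau_1$ as a problem [Bi, §3]. Neeb [Ne] treated it on a covering of the identity component, allowing a quotient of $\mathcal K$ as kernel.

**Theorem C.** *For $n\ge2$ there is a smooth $\mathcal K$-valued $2$-cocycle on the whole group $\mathrm{Diff}(\mathbb T^n)$ whose Lie algebra class is $[\tau_1]$.*

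Theorem A is the main result. Its proof studies foliations together with a filling in one higher codimension. Such fillings have Chern numbers and can be multiplied. An explicit twisting operation then generates all possible Chern numbers from those of weights two and three. We make no claim about injectivity in degrees above $2n+1$.

Several ideas have predecessors. Morita [Mo] used products to propagate variation. The twisting operation is a relative form of Heitsch's residue construction. The passage to homotopy groups by the rational Hurewicz theorem follows Hurder.

### Results used

**(Q1)** (Mather, Thurston [Ma, T2].) The space $F_n$ is $(n+1)$-connected, and $\mathrm{Diff}_c(\mathbb R)$ is perfect. The natural map $B\overline{\mathrm{Diff}}_c(\mathbb R^n)\to\Omega^nF_n$ is an isomorphism on integral homology. Its source classifies foliated $\mathbb R^n$-products with compact support.

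**(Q2)** (Thurston [T1].) Some closed oriented $3$-manifold has a smooth family of cooriented codimension one foliations with nonconstant Godbillon–Vey number.

**(Q3)** ([HLM, MR].) For $0<\vartheta<2\pi/3$, the sphere $S^3$ has a hyperbolic cone structure with angle $\vartheta$ along the figure-eight knot. Its holonomy depends smoothly on $\vartheta$. The meridian acts by $z\mapsto e^{i\vartheta}z$ and the longitude by $z\mapsto e^{\ell}z$, where $\ell>0$ and $\cosh(\ell/2)=1+\cos\vartheta-\cos2\vartheta$. The volume satisfies $\mathrm{Vol}'(\vartheta)=-\ell/2$.

**(Q4)** (Bustamante, Farrell, Jiang [BFJ, Theorem D].) The vertical tangent bundle of a smooth torus bundle over a compact manifold has vanishing rational Pontryagin classes. The same therefore holds for the universal torus bundle.

**(Q5)** (Billig, Neeb [BN]; Dzhumadil'daev [D].) For $n\ge2$, the continuous cohomology $H^2(\mathrm{Vect}(\mathbb T^n),\mathcal K)$ is spanned by $\tau_1$, $\tau_2$ and the cocycles $(v,w)\mapsto[i_wi_v\omega]$ for $[\omega]\in H^3(\mathbb T^n;\mathbb R)$. The classes of $d\tau_1$ and $d\tau_2$ in $H^2(\mathrm{Vect}(\mathbb T^n),\Omega^2)$ are independent.

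Theorem A uses only (Q1)–(Q3).

## 2. Blocks and their Chern numbers

For a foliation of codimension $q$, let $\mathcal I$ be the ideal of forms generated by the conormal bundle. Then $d\mathcal I\subset\mathcal I$ and $\mathcal I^{q+1}=0$.

Suppose $\varpi$ is a local frame of the conormal bundle and $d\varpi=-\theta\wedge\varpi$. The Bott connections on the normal bundle $\nu$ are those whose matrix is congruent to $\theta$ modulo $\mathcal I$. Their curvature has entries in $\mathcal I$.

**Definition.** A *block of weight $q\geq1$* is a pair $(U,Z)$ with the following properties.

- $U$ is a compact manifold with boundary, of any dimension. It carries a codimension $q$ foliation with trivial normal bundle.
- On a collar $\partial U\times[0,1)$ the leaves are $L\times\{t\}$, where $L$ runs through the leaves of a codimension $q-1$ foliation of $\partial U$.
- $Z\in H_{2q}(U,\partial U;\mathbb Q)$.

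For $\varphi\in\Lambda_q$, the closed form $\varphi(\Omega)$ lies in $\mathcal I^q$, so it restricts to zero on $\partial U$. The same is true of the transgression form between any two Bott connections. Hence
$$\chi(U,Z)(\varphi)=\langle\varphi(\Omega),Z\rangle$$
defines an element $\chi(U,Z)\in\Lambda_q^*$ that does not depend on the connection. We call it the *Chern numbers* of the block. Let $\mathcal A_q\subset\Lambda_q^*$ be the $\mathbb Q$-span of all such elements.

We usually take a connection which, on the collar, is the sum of a Bott connection for $\partial U$ and a trivial connection. Then $\varphi(\Omega)$ vanishes on the collar.

**Lemma 1.** *Every $f\in\mathcal A_{n+1}$ satisfies $f(c_{n+1})=0$. Some positive integer multiple of $f|_{I_n}$ lies in the image of $\pi_{2n+1}(F_n)$.*

*Proof.* Let $\widehat F_n$ be the homotopy fibre of $B\Gamma_n\to BO(n+1)$. It classifies codimension $n$ structures with a framing of $\nu\oplus\mathbb R$.

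Take the sum of a Bott connection and the trivial connection. Its Chern–Simons forms in this framing define classes $\hat s(\varphi)\in H^{2n+1}(\widehat F_n;\mathbb R)$ for $\varphi\in\Lambda_{n+1}$. They restrict to $s(\varphi)$ on $F_n$, and $s(c_{n+1})=0$.

The boundary of a block of weight $n+1$ maps to $\widehat F_n$. By Stokes' theorem,
$$\chi(U,Z)(\varphi)=\langle\hat s(\varphi),\partial Z\rangle .$$

There is a fibration $F_n\to\widehat F_n\to O(n+1)/O(n)=S^n$. Its Wang sequence contains
$$H_{2n+1}(F_n)\to H_{2n+1}(\widehat F_n)\to H_{n+1}(F_n).$$
The last group vanishes by (Q1). So the image of $\partial Z$ comes from $H_{2n+1}(F_n;\mathbb Q)$. Since $F_n$ is $(n+1)$-connected, the rational Hurewicz theorem identifies this group with $\pi_{2n+1}(F_n)\otimes\mathbb Q$. ∎

### The ring structure

Write $\varphi(A\oplus B)=\sum\varphi'(A)\varphi''(B)$ with $\varphi',\varphi''$ homogeneous. The rule $(fg)(\varphi)=\sum f(\varphi')g(\varphi'')$ makes $\Lambda^*=\bigoplus\Lambda_q^*$ a commutative ring.

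Let $x_m\in\Lambda_m^*$ be evaluation on the $1\times1$ matrix $(1)$, so that $x_0=1$. Then $(x_{m_1}\cdots x_{m_k})(\varphi)$ is the coefficient of $t_1^{m_1}\cdots t_k^{m_k}$ in $\varphi(\mathrm{diag}(t_1,\dots,t_k))$. The monomials in the $x_m$ are thus dual to the monomial symmetric functions, and
$$\Lambda^*=\mathbb R[x_1,x_2,\dots].$$

Let $\mathcal J$ be the ideal $(x_2,x_3,\dots)$. The only monomial that is nonzero on $c_q$ is $x_1^q$. Hence $\mathcal J_q$ is the annihilator of $c_q$, and restriction identifies $\mathcal J_{n+1}$ with $I_n^*$. Lemma 1 gives $\mathcal A_q\subset\mathcal J_q$ for $q\ge2$. We will prove equality.

**Lemma 2.** $\mathcal A_q\cdot\mathcal A_{q'}\subset\mathcal A_{q+q'}$.

*Proof.* Give $U\times U'$ the product foliation, the sum connection and the class $Z\times Z'$. For $\varphi$ of weight $q+q'$ we have
$$\varphi(\Omega\oplus\Omega')=\sum\varphi'(\Omega)\wedge\varphi''(\Omega').$$
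Only terms of weights exactly $(q,q')$ can be nonzero, and these vanish near the boundary. The value on $Z\times Z'$ is therefore $(\chi(U,Z)\chi(U',Z'))(\varphi)$.

It remains to round the corner. On $\partial U\times\partial U'\times[0,1)^2$ the leaves are $L\times L'\times\{(t,t')\}$. Round the corner of the square along a smooth curve. A collar of this curve, agreeing with the given collars at its ends, gives a collar of the required form. The form above vanishes on the part removed. ∎

## 3. The twisting operation

Let $g_m=\sum_{i+j=m}x_ix_j\in\Lambda_m^*$. This is evaluation on the $2\times2$ identity matrix.

**Proposition 3.** *There is a constant $\kappa\ne0$ with the following property. Let $(U,Z)$ be a block of weight $q$. Let $h$ be a $1$-form on $U$, pulled back from $\partial U$ on the collar, such that $y=dh$ lies in $\mathcal I_U$. Then there is a block of weight $q+2$ with Chern numbers*
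$$\varphi\longmapsto\kappa\sum g_m(\varphi'')\,\big\langle\varphi'(\Omega_U)\wedge y^{m-2},Z\big\rangle. \tag{1}$$
*The sum is over the terms in which $\varphi''$ has weight $m\ge2$.*

*Proof.* **Step 1: the manifold.** Let $\Gamma\subset SL_2(\mathbb R)$ be a lift of the fundamental group of a closed hyperbolic surface $\Sigma$ of genus $3$. Let $V\to\Sigma$ be the associated flat plane bundle, with flat connection $\nabla$. Its Euler number is $\pm2$, so $V\oplus\mathbb R$ is trivial.

For the natural metric on $V$, the unit circle bundle is $S=\Gamma\backslash SL_2(\mathbb R)$. In the tautological frame $(e_1,e_2)$ over $S$, the matrix of $\nabla$ is the Maurer–Cartan form
$$\begin{pmatrix}\alpha&\gamma\\ \beta&-\alpha\end{pmatrix},\qquad d\alpha=\beta\wedge\gamma,\quad d\beta=2\alpha\wedge\beta .$$
Put $a=d\alpha$ and $\kappa=\int_S\alpha\wedge a\ne0$.

Let $DV$ be the disc bundle of radius $4$. Put $Y=U\times DV$, with the class $Z\times[DV]$. Away from the zero section we identify $DV$ with $(0,4]\times S$, with radial coordinate $r$, and orient it accordingly.

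**Step 2: the foliation.** Choose a smooth function $\eta(r)$ equal to $r$ on $[0,3]$ and to $0$ near $4$. Put
$$\omega=\alpha+h,\qquad \zeta=dr+\eta\,\omega,\qquad \mathcal I_Y=(\mathcal I_U,\beta,\zeta).$$
This ideal is closed under $d$, because $d\beta=2\alpha\wedge\beta$ and
$$d\zeta=-\eta'\omega\wedge\zeta-\eta\,\gamma\wedge\beta+\eta\, y. \tag{2}$$

For $r\le3$ the tautological vector $v=re_1$ satisfies $(\nabla+h)v=\zeta e_1+r\beta e_2$. The components of $(\nabla+h)v$ in a local frame of $V$ are smooth across $r=0$ and restrict to a coframe on each disc. So $\mathcal I_Y$ defines a smooth foliation of codimension $q+2$ on all of $Y$.

Its normal bundle is isomorphic to $V\oplus\nu_U$, which is trivial since $q\geq1$. Near $r=4$ we have $\zeta=dr$. Thus both boundary faces have collars of the required form, and we round the corner as in Lemma 2.

**Step 3: the connection.** The tangent bundle of the discs is a holonomy-invariant subbundle of $\nu_Y$, with quotient $\nu_U$. We may therefore use a block triangular Bott connection. Only its diagonal blocks affect $\varphi(\Omega_Y)$. On $\nu_U$ we use the given connection.

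Choose cutoff functions $j(r)$ and $k(r)$ as follows: $j=1$ near $0$ and $j=0$ for $r\ge1$; $k=1$ for $r\le2$ and $k=0$ for $r\ge3$. On the tangent bundle of the discs, in the frame $(e_1,re_2)$ dual to $(\zeta,\beta)$, take
$$\theta=\begin{pmatrix}\eta'\omega&\eta\,\gamma\\ j\beta/r&-2\alpha+k\zeta/r\end{pmatrix}.$$
By (2) this is a Bott connection. Near $r=0$ it is exactly $\nabla+h$, so it extends smoothly across the zero section.

**Step 4: the integral.** For $r>0$ let $\mathcal I'=(\mathcal I_U,\beta)$. This ideal is closed under $d$, and $(\mathcal I')^{q+2}=0$.

For $0<r\le1$, the connection $\theta$ differs from $\nabla+h$ by a multiple of $\beta$. Its curvature therefore lies in $\mathcal I'$, and $\varphi(\Omega_Y)=0$ there.

For $r\ge1$ the matrix $\theta$ is triangular. Its diagonal curvature entries are
$$\eta''\,dr\wedge\omega+\eta'(y+a),\qquad k'\,dr\wedge\omega+k(y+a)-2a .$$
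Let $P(t_1,t_2)=\varphi''(\mathrm{diag}(t_1,t_2))$, a symmetric polynomial of degree $m$. Regard
$$P_r=P\big(\eta'(r)(y+a),\ k(r)(y+a)-2a\big)$$
as a polynomial in commuting variables $y,a$. By the chain rule, $\partial_rP_r$ is divisible by $y+a$. Since $(dr\wedge\omega)^2=0$, the value of $\varphi''$ on the curvature of $\theta$ is
$$P_r+dr\wedge\omega\wedge\frac{\partial_rP_r}{y+a}.$$

The product $\varphi'(\Omega_U)P_r$ lies in $(\mathcal I')^{q+2}=0$. Integrating the other term over $1\le r\le4$ gives $(\alpha+h)\wedge Q$, where
$$Q=\frac{P(0,-2a)-P(y+a,y-a)}{y+a}.$$
On integration over the $3$-manifold $S$, only $\alpha\wedge a$ contributes. The result is $\kappa$ times the coefficient of $a$ in $Q$.

For $m\le1$ the polynomial $Q$ is constant, so this coefficient is zero. For $m\ge2$ we have $P(0,-2a)=O(a^2)$. Symmetry gives $P(y+a,y-a)=P(1,1)y^m+O(a^2)$. Hence the coefficient of $a$ is $P(1,1)y^{m-2}$. This proves (1). ∎

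Define
$$\mathcal V_q=\{f\in\Lambda_q^*:\ \mathbb Rf\subset\mathcal A_q\}.$$
This is a real vector space, and $\mathcal V_q\mathcal V_{q'}\subset\mathcal V_{q+q'}$ by Lemma 2. Define an operator $D$ on $\Lambda^*$ by $(Df)(\varphi)=f(c_1\varphi)$. Then $Dx_m=x_{m-1}$.

**Corollary 4.**

(a) $g_3\in\mathcal V_3$.

(b) *If $f\in\mathcal V_q$ and $0\le i\le q$, then $g_{i+2}\,D^if\in\mathcal V_{q+2}$.*

*Proof.* (a) Take $U=S^1\times[0,1]$, foliated by circles, with coordinates $(u,t)$ and $\Omega_U=0$. Let $h=\lambda\rho(t)\,du$, where $\rho=0$ near $0$ and $\rho=1$ near $1$. Formula (1) gives $\pm\kappa\lambda g_3$, for any real $\lambda$.

(b) For any block, write its Bott connection $\theta_U$ in a global frame that is constant in the collar direction. Take $h=\lambda\,\mathrm{Tr}\,\theta_U$, so that $y=\lambda c_1(\Omega_U)$. Formula (1) shows that
$$\kappa\sum_{i=0}^q\lambda^i\,g_{i+2}D^if\in\mathcal A_{q+2}\qquad\text{for all } f\in\mathcal A_q .$$
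Take $\lambda=0,1,\dots,q$ and invert the Vandermonde matrix over $\mathbb Q$. This gives $\kappa g_{i+2}D^if\in\mathcal A_{q+2}$ for each $i$. If $f\in\mathcal V_q$, apply this to every real multiple of $f$. ∎

## 4. Weights two and three

Consider a smooth family $\mathcal F_t$ of cooriented codimension $n$ foliations of a closed oriented manifold $W^{2n+1}$. Reparametrize it to be constant near $t=0$ and $t=1$. It then defines a codimension $n+1$ foliation of $W\times[0,1]$ with the required collars and with normal bundle $\nu\oplus\mathbb R$.

Let $h_1$ denote the trace of a Bott connection in oriented orthonormal frames. For $\psi\in\Lambda_n$, Stokes' theorem gives
$$\int_{W\times[0,1]}(c_1\psi)(\Omega)=\pm\Big[\int_Wh_1\wedge\psi(\Omega_t)\Big]_{t=0}^{t=1}. \tag{3}$$

Apply this to subintervals of the family in (Q2). The $\mathbb Q$-subspace $\mathcal A_2$ of the line $\mathcal J_2=\mathbb Rx_2$ then contains an interval. Hence
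$$\mathcal V_2=\mathcal J_2. \tag{4}$$

For weight three we need the next proposition. It is a form of Rasmussen's theorem, and the construction is in the spirit of Thurston's. We prove the precise version required.

**Proposition 5.** *There is a smooth family of flat oriented $S^2$-bundles over a closed oriented $3$-manifold $N$ along which $\int h_1(c_1^2-4c_2)$ is not constant.*

*Proof.* Give a flat $S^2$-bundle a fibrewise metric. Its normal bundle is the vertical tangent bundle. There is a unique Bott connection that is the Levi-Civita connection along the fibres. Let $\mu$ be the fibre integral of $h_1(c_1^2-4c_2)$. This $3$-form on the base is natural under pullback of flat bundles with metric.

Suppose a Lie group $H$ acts on $S^2$, with a compact subgroup $K$ acting by rotations. If the holonomy lies in $H$, an equivariant map from the universal cover of the base to $H/K$ defines a fibrewise metric. The form $\mu$ is then pulled back from an invariant $3$-form on $H/K$. We use two such actions.

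**The conformal action.** For $H=PSL_2(\mathbb C)$ we have $\mu=k_1\,\mathrm{vol}$ on $\mathbb H^3$. We claim that $k_1\ne0$.

Write the visual metric from $p\in\mathbb H^3$ as $e^{2\phi(p,z)}|dz|^2$. The connection is complex linear, with form $2\phi_z\,dz$. Its curvature $x$ is divisible by $dz$, so $x^2=0$. Since $c_1=x+\bar x$ and $c_2=x\bar x$, we get $c_1^2=2c_2$. Therefore
$$h_1(c_1^2-4c_2)=-h_1(dh_1)^2,\qquad h_1=-2\,d_p\phi .$$
In the ball model, with $\xi\in S^2\subset\mathbb R^3$, the conformal factor relative to the round metric is $(1-|p|^2)/|p-\xi|^2$. At $p=0$ this gives
$$h_1=-4\sum\xi_i\,dp_i,\qquad dh_1=-4\sum d\xi_i\wedge dp_i.$$
So $h_1(dh_1)^2$ is a nonzero multiple of $\mathrm{area}_{S^2}\wedge dp_1\wedge dp_2\wedge dp_3$. This proves the claim.

**An action of $SL_2(\mathbb R)\times\mathbb R$.** Write $z=e^sw$ with $w\in S^1\subset\mathbb R^2$. Fix a smooth function $\rho(s)$ equal to $0$ for $|s|\le1$ and to $1$ for $|s|\ge2$. For $\ell>0$, let $\Phi_\ell^t$ be the flow of $\rho(s/\ell)\partial_s$. Define
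$$(g,t)\cdot(w,s)=\Big(\frac{gw}{|gw|},\ \Phi_\ell^{\,t\pm\log|gw|}(s)\Big),$$
with the sign $+$ for $s\le0$ and $-$ for $s\ge0$.

This is an action because $\log|gw|$ is a cocycle. It is smooth near $s=0$, where the flow is stationary. Near the two poles it is linear in the coordinates $e^{s}w$ and $e^{-s}w$ respectively. The subgroup $SO(2)$ acts by rotations. Thus $\mu=k_2(\ell)\,\mathrm{vol}$ on $\mathbb H^2\times\mathbb R$.

Suppose $k_2(\ell)\ne0$ for some $\ell$. Take $N=\Sigma\times S^1$, with holonomy $\Gamma$ on $\Sigma$ and $\Phi^t_\ell$ on $S^1$. Then $\int_N\mu=k_2(\ell)\,t\,\mathrm{area}(\Sigma)$ varies with $t$, and we are done. So we may assume that $k_2(\ell)=0$ for all $\ell$.

**The gluing.** Let $\vartheta$ range over a small interval in $(0,2\pi/3)$, and let $\ell=\ell(\vartheta)$ be as in (Q3). We build $N$ from three pieces. On each gluing torus, $u$ is the longitude coordinate, and the meridian has holonomy $R_\vartheta$, the rotation by $\vartheta$.

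*First piece.* Let $N_1$ be the exterior of the figure-eight knot, with the cone holonomy. Map $N_1$ onto the cone manifold by collapsing a boundary collar onto the knot. Developing this map gives an equivariant map to $\mathbb H^3$, and
$$\int_{N_1}\mu=k_1\mathrm{Vol}(\vartheta).$$
Near the boundary we arrange that the metric is the round one transported by $s\mapsto s+\ell u$.

*Second piece.* Let $N_2$ be a one-holed torus times $S^1$. The boundary of the one-holed torus is the meridian.

Write $R_\vartheta=[A_\vartheta,B_\vartheta]$ in $SL_2(\mathbb R)$. This can be done smoothly in $\vartheta$ on a small interval, because $R_\vartheta$ is a commutator and the commutator map is a submersion at noncommuting pairs. Use the second action, with holonomy $A_\vartheta,B_\vartheta$ on the one-holed torus and $\Phi_\ell^\ell$ on $S^1$.

Choose an equivariant map to $\mathbb H^2\times\mathbb R$ that equals $(o,\ell u)$ near the boundary, where $o$ is fixed by $SO(2)$. Since $k_2=0$, we have $\mu=0$ on $N_2$.

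*Third piece.* The longitude holonomies of the first two pieces are $s\mapsto s+\ell$ and $\Phi_\ell^\ell$. For $\ell=1$ they differ by an element of $\mathrm{Diff}_c(\mathbb R)$, which is a product of commutators by (Q1). Conjugating this relation by $s\mapsto\ell s$ gives the corresponding relation for every $\ell$, smoothly in $\ell$.

We obtain flat $S^2$-bundles over a fixed surface $\Sigma'$ with two boundary circles, carrying these two holonomies. All their holonomy acts only on $s$, so it commutes with rotations. Put $N_3=\Sigma'\times S^1$, with holonomy $R_\vartheta$ on $S^1$.

Extend the two boundary metrics to a rotation-invariant fibrewise metric over $\Sigma'$. The flat bundle with metric over $N_3$ is then locally pulled back from a surface. So $\mu=0$ on $N_3$.

On $N=N_1\cup N_3\cup N_2$ we get a smooth family of flat bundles with $\int_N\mu=k_1\mathrm{Vol}(\vartheta)$. This is not constant, by (Q3). ∎

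We now turn this family into blocks. By Smale's theorem $\mathrm{Diff}^+(S^2)\simeq SO(3)$, the underlying bundle is the sphere bundle of an oriented rank three bundle $E\to N$. The bundle $\nu\oplus\mathbb R$ is the pullback of $E$.

Let $\widetilde N\to N$ be the $SO(3)$ frame bundle of $E$. Since $H^4(N;\mathbb Q)=0$, the rational Gysin sequence lifts $[N]$ to $H_3(\widetilde N;\mathbb Q)$. Pull the family back to $\widetilde N$ and take the class lying over this lift. The normal bundle is now trivial, and the integrals in (3) are unchanged.

Thus the values of $\mathcal A_3$ on $c_1^3-4c_1c_2$ fill an interval, and hence all of $\mathbb R$. On the other hand, $\mathcal A_3\supset\mathbb Rg_3$ by Corollary 4(a), and
$$g_3(c_1^3-4c_1c_2)=8-8=0.$$
Since $\mathcal A_3\subset\mathcal J_3$ and $\dim\mathcal J_3=2$, we conclude that
$$\mathcal V_3=\mathcal J_3. \tag{5}$$

## 5. Proof of Theorem A

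**Proposition 6.** *$\mathcal V_q=\mathcal J_q$ for every $q\ge2$.*

*Proof.* For $m\ge3$, the element $g_m-2x_m$ is a polynomial in $x_1,\dots,x_{m-1}$ lying in the ideal $(x_2,\dots,x_{m-1})$. So $\mathcal J$ is spanned by the monomials
$$x_1^e\cdot(\text{a nonempty product of elements of the list } x_2,g_3,g_4,\dots).$$

We use induction on $q$, starting from (4) and (5). Let $q\ge4$. Then $x_{q-2}\in\mathcal V_{q-2}$. Corollary 4(b), with $i=q-2$ and $i=q-3$, gives
$$g_q\in\mathcal V_q,\qquad x_1g_{q-1}\in\mathcal V_q .$$

Every other spanning monomial of weight $q$ is of one of two kinds.

- It has at least two factors from the list. Then it is a product of two elements of $\mathcal J$ of smaller weight, and Lemma 2 applies.
- It equals $x_1^2f$ with $f\in\mathcal J_{q-2}$. Since $g_2=x_1^2+2x_2$, we have $x_1^2f=g_2f-2x_2f$. The first term lies in $\mathcal V_q$ by Corollary 4(b) with $i=0$. The second does by Lemma 2. ∎

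Let $A\subset I_n^*$ be the image of $\pi_{2n+1}(F_n)$. By Proposition 6 and Lemma 1,
$$I_n^*=\bigcup_{k\ge1}\tfrac1kA. \tag{6}$$
It remains to remove the denominators.

Every element of $\pi_{2n+1}(F_n)$ is represented by a framed foliation of $S^{2n+1}\times\mathbb R^n$, namely the graph of a Haefliger structure [Ha]. Consider all pairs $(\varpi,\theta)$ on this manifold such that $\varpi$ is an $n$-tuple of pointwise independent $1$-forms, $\theta$ is a matrix of $1$-forms, and $d\varpi=-\theta\wedge\varpi$. They form a $G_\delta$ subset of a separable Fréchet space, hence a Polish space.

The group $A$ is the image of this space under the continuous map
$$(\varpi,\theta)\longmapsto\Big(\varphi\mapsto\int_{S^{2n+1}\times0}T\varphi(\theta)\Big).$$
So $A$ is an analytic set, and therefore Lebesgue measurable. By (6) it has positive measure. By Steinhaus' theorem, $A=A-A$ contains a neighbourhood of $0$. Hence $A=I_n^*$. ∎

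## 6. Proof of Theorem B

We first recall the classes, using simplicial differential forms on the universal flat $M$-bundle. For odd $i$, comparing a Bott connection with a metric connection gives a form $h_i$ with $dh_i=c_i(\Omega)$. For a monomial $\varphi=c_ic_J$ with $i$ odd, $B_\varphi$ is the fibre integral of $h_ic_J$.

For $M=\mathbb T^n$, all the forms $c_i(\Omega)$ are exact by (Q4). Every monomial of $I_n$ is a product $c_ic_J$ with $J$ nonempty. We define $B_\varphi$ by the same formula, with any primitive $h_i$ of $c_i(\Omega)$. The class does not depend on the primitive, because $c_J(\Omega)$ is exact. The usual homotopy argument shows that it does not depend on the Bott connection.

Let $f\in I_n^*$. By Theorem A it is realized by an element of $\pi_{2n+1}(F_n)=\pi_{n+1}(\Omega^nF_n)$. By (Q1), the Hurewicz image of this element comes from an integral $(n+1)$-cycle $X$ with a compactly supported foliated product $X\times\mathbb R^n$. By construction,
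$$\int_{X\times\mathbb R^n}T\varphi=f(\varphi)\qquad(\varphi\in I_n).$$

Embed a ball containing the support in $M$, and extend the foliation horizontally to $X\times M$. Choose a metric on $M$ that is Euclidean on the ball; for the torus, choose a flat metric. Choose a Bott connection equal to the Levi-Civita connection outside a compact subset of the ball. Take $h_i$ to be the transgression form between the two connections.

Then $h_ic_J$ is supported over the ball. There it differs from $T\varphi$ by the differential of a compactly supported form. So $\langle B_\varphi,X\rangle=f(\varphi)$, which proves both surjectivity statements.

Finally, choose $k$ disjoint balls in $M$. On the product of $k$ copies of $B\overline{\mathrm{Diff}}_c(\mathbb R^n)$, the class $B_\varphi$ pulls back to $\sum_j\mathrm{pr}_j^*B_\varphi$. Take a nonzero homogeneous graded-commutative polynomial of degree $k$ in these classes. The Künneth component of its pullback having degree $n+1$ in every factor is its polarization. This is nonzero, because the classes are linearly independent on each factor. ∎

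## 7. Proof of Theorem C

Let $G=\mathrm{Diff}(\mathbb T^n)$. On the nerve of $GL_n(\mathbb R)$ consider the forms
$$C=\mathrm{Tr}(f^{-1}df\wedge dg\,g^{-1})\in\Omega^2(GL_n\times GL_n),\qquad H=\pm\tfrac13\mathrm{Tr}\big((g^{-1}dg)^3\big)\in\Omega^3(GL_n).$$
For the appropriate sign, $(H,C)$ is a cocycle of total degree $4$ in the simplicial de Rham complex [BSS]. Its class is a multiple of $p_1$, which spans $H^4(BGL_n(\mathbb R);\mathbb R)$.

By the chain rule, the Jacobian maps the nerve $G^\bullet\times\mathbb T^n$ of the action groupoid to the nerve of $GL_n(\mathbb R)$. On realizations, this map classifies the vertical tangent bundle of the universal torus bundle.

The manifolds $G^k\times\mathbb T^n$ admit smooth partitions of unity and satisfy de Rham's theorem [KM, §§34, 42, 43]. So their simplicial de Rham complex computes the real cohomology of the realization. By (Q4), the pullback of $(H,C)$ is exact.

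Hence there are forms $b_k\in\Omega^{3-k}(G^k\times\mathbb T^n)$ such that, with $\delta$ the simplicial coboundary,
$$\delta b_1+db_2=C,\qquad \delta b_2=db_3 .$$
Restrict these forms to the $\mathbb T^n$ direction. They become smooth group cochains with values in forms on $\mathbb T^n$, and $\delta$ becomes the group coboundary. By the second equation,
$$c=\tfrac12[b_2]:\ G\times G\to\mathcal K$$
is a smooth $2$-cocycle. Let $\sigma$ be its Lie algebra cocycle, the antisymmetrized mixed second derivative at the identity. We show that $[\sigma]=[\tau_1]$.

The restriction of $C$ is Billig's cocycle [Bi, Theorem 3.2]. Its Lie algebra cocycle is $2\,\mathrm{Tr}(dv^J\wedge dw^J)=2\,d\tau_1$. So the first equation gives $[d\sigma]=[d\tau_1]$.

For a closed $3$-form $\omega$, the cocycle $d(i_wi_v\omega)$ is, up to sign, the coboundary of $v\mapsto i_v\omega$. By (Q5) it follows that
$$[\sigma]=[\tau_1]+[\,i_wi_v\omega\,]$$
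for some $3$-form $\omega$ with constant coefficients.

Restrict to the subgroup of translations. This group is compact, so averaging shows that $c$ is a smooth coboundary on it. Also, $\tau_1$ vanishes on constant vector fields. Hence $(v,w)\mapsto[i_wi_v\omega]$ is a coboundary on the abelian Lie algebra of constant fields.

Averaging over translations maps $\mathcal K$ equivariantly onto the trivial module of constant $1$-forms. An abelian Lie algebra has no nonzero coboundaries with values in a trivial module. So $i_wi_v\omega=0$ for all constant $v,w$. Thus $\omega=0$ and $[\sigma]=[\tau_1]$. ∎

The extension requested in [Bi] is therefore $G\times\mathcal K$, with product
$$(F_1,\alpha_1)(F_2,\alpha_2)=\big(F_1F_2,\ F_2^*\alpha_1+\alpha_2+c(F_1,F_2)\big).$$
The proof establishes the existence of $c$ but does not give a closed formula for it.

## References

[Bi] Y. Billig, *Abelian extensions of the group of diffeomorphisms of a torus*, arXiv:math/0302007.

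[BN] Y. Billig, K.-H. Neeb, *On the cohomology of vector fields on parallelizable manifolds*, Ann. Inst. Fourier 58 (2008); arXiv:0705.3382.

[Bo] R. Bott, *On the characteristic classes of groups of diffeomorphisms*, Enseign. Math. 23 (1977).

[BH] R. Bott, A. Haefliger, *On characteristic classes of Γ-foliations*, Bull. Amer. Math. Soc. 78 (1972).

[BSS] R. Bott, H. Shulman, J. Stasheff, *On the de Rham theory of certain classifying spaces*, Adv. Math. 20 (1976).

[BFJ] M. Bustamante, F. T. Farrell, Y. Jiang, *Rigidity and characteristic classes of smooth bundles with nonpositively curved fibers*, J. Topol. 9 (2016); arXiv:1602.01373.

[D] A. Dzhumadil'daev, *Virasoro type Lie algebras and deformations*, Z. Phys. C 72 (1996).

[F] D. B. Fuks, *Non-trivialité des classes caractéristiques de g-structures* (two notes), C. R. Acad. Sci. Paris 284 (1977).

[Ha] A. Haefliger, *Homotopy and integrability*, Lecture Notes in Math. 197 (1971).

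[He] J. Heitsch, *Independent variation of secondary classes*, Ann. of Math. 108 (1978).

[HLM] H. Hilden, M. T. Lozano, J. M. Montesinos-Amilibia, *On a remarkable polyhedron geometrizing the figure eight knot cone manifolds*, J. Math. Sci. Univ. Tokyo 2 (1995).

[Hu1] S. Hurder, *On the secondary classes of foliations with trivial normal bundles*, Comment. Math. Helv. 56 (1981).

[Hu2] S. Hurder, *Classifying foliations*, arXiv:0804.1240.

[Hu3] S. Hurder, *Characteristic classes for flat Diff(M)-foliations*, arXiv:2311.09160.

[KM] A. Kriegl, P. Michor, *The Convenient Setting of Global Analysis*, Amer. Math. Soc., 1997.

[Ma] J. Mather, *Integrability in codimension 1*, Comment. Math. Helv. 48 (1973); *On the homology of Haefliger's classifying space*, in Differential Topology (C.I.M.E., Varenna, 1976).

[MR] A. Mednykh, A. Rasskazov, *Volumes and degeneration of cone-structures on the figure-eight knot*, Tokyo J. Math. 29 (2006).

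[Mi] T. Mizutani, *On Thurston's construction of a surjective homomorphism $H_{2n+1}(B\Gamma_n,\mathbb Z)\to\mathbb R$*, Adv. Stud. Pure Math. 72 (2017).

[Mo] S. Morita, *A remark on the continuous variation of secondary characteristic classes for foliations*, J. Math. Soc. Japan 29 (1977).

[Na] S. Nariman, *The van Est isomorphism for diffeomorphism groups as homotopy descent*, arXiv:2612.10479.

[Ne] K.-H. Neeb, *Lie groups of bundle automorphisms and their extensions*, arXiv:0709.1063.

[R] O. H. Rasmussen, *Continuous variation of foliations in codimension two*, Topology 19 (1980).

[T1] W. Thurston, *Noncobordant foliations of $S^3$*, Bull. Amer. Math. Soc. 78 (1972).

[T2] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974).

[T3] W. Thurston, *The theory of foliations of codimension greater than one*, Comment. Math. Helv. 49 (1974).
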